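# Uniform Generation and Approximate Counting of Smooth Numbers in Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Introduction

A positive integer is *$y$-smooth* when none of its prime factors exceeds $y$. The number $\Psi(x,y)$ of such integers up to $x$ has been studied since Dickman (1930), and it governs the running time of the subexponential methods for factoring and for discrete logarithms. Two computational problems come with it: estimating $\Psi(x,y)$ to a prescribed accuracy, and drawing a $y$-smooth integer up to $x$ uniformly at random. The input has $O(\log x)$ bits, and the proportion of smooth numbers can be exponentially small in this length. Testing random integers therefore solves neither problem efficiently.

For $y=x$, Bach (1988) and Kalai (2003) generate a uniform integer, together with its factorization, in polynomial time. Bach and Sorenson (2020) took up the case of general $y$. Their exact generator takes exponential time, and their fast one is approximate and heuristic. On the counting side, Bernstein (2002) computes arbitrarily tight bounds for $\Psi(x,y)$ in time roughly $y$. Parsell and Sorenson (2006) lower this to roughly $y^{2/3}$. Assuming the Riemann hypothesis, they reach polynomial time when $\log y$ is a fractional power of $\log x$.

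We solve both problems in polynomial time, for all $x\ge y\ge 2$ and with no unproved hypothesis.

**Random generation.** We give an algorithm that runs in time polynomial in $\log x$ and produces an *exactly uniform* $y$-smooth integer up to $x$, with its factorization (Theorem 3.1).

**Approximate counting.** We give a *deterministic* algorithm that computes $\Psi(x,y)$ within relative error $\varepsilon$, in time polynomial in $\log x$ and $1/\varepsilon$ (Theorem 4.1).

**Ambiguous descriptions.** Both proofs rest on describing a smooth number by one of its prime factors and the remaining cofactor. A number has fewer such descriptions than binary digits. The resulting inequality replaces all fine information about the distribution of primes, so the estimates of Chebyshev and Mertens are enough.

### Structure of the sections

Section 1 fixes the definitions and reviews earlier methods. Section 2 introduces the description and uses it to show that Rankin's upper bound loses only a polynomial factor. Section 3 turns this fact into a generator. Section 4 presents the approximation scheme, and Section 5 carries both results over to integers of a given binary length. Section 6 lists some open problems. A subroutine that estimates the number of primes is analysed in the appendix.

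## 1. Preliminary Notions

In this section we say what is required of the two algorithms and collect the classical facts they use. We then indicate where the ingredients of our constructions come from.

### 1.1 Basic definitions

Throughout, $x\ge y\ge2$ are integers and $n\ge 2$ is the number of binary digits of $x$. "Smooth" means $y$-smooth. We write $S$ for the set of smooth integers in $[1,x]$, and $\Psi=\Psi(x,y)=\#S$. An integer $m\le x$ has fewer than $n$ prime factors, counted with multiplicity.

Time is measured in bit operations, and the only source of randomness is a fair coin. The letter $p$ denotes a prime, and all implied constants are absolute. The first definition follows Jerrum, Valiant and Vazirani (1986).

**Definition 1.1.** A *uniform random generator* (u.r.g.) is an algorithm that, on input $x,y$,

1. returns an element of $S$ or the failure symbol $\bot$,
2. returns all elements of $S$ with the same probability, and
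3. returns $\bot$ with probability less than $1/4$.

Running a polynomial time u.r.g. until it succeeds gives an exactly uniform sample in expected polynomial time.

**Definition 1.2.** A *deterministic approximation scheme* is a deterministic algorithm that, on input $x,y$ and a rational $\varepsilon\in(0,1)$, returns a number in $[(1-\varepsilon)\Psi,(1+\varepsilon)\Psi]$. It is *fully polynomial* if its time is polynomial in the input length and $1/\varepsilon$.

### 1.2 Classical facts

Let $\pi(t)$ be the number of primes up to $t$, and let $\zeta(\alpha,y)=\prod_{p\le y}(1-p^{-\alpha})^{-1}$ for $\alpha>0$. We use the estimates of Chebyshev and Mertens in the form

$$\pi(t)\ge \frac{t}{3\log_2 t}\quad\text{for real } t\ge2,\qquad\qquad \zeta(1,y)=O(\ln y); \tag{1}$$

see Shoup (2009, Chapter 5). Primality can be decided in deterministic polynomial time (Agrawal, Kayal and Saxena, 2004). A solution of a feasible system of rational linear inequalities can also be found in deterministic polynomial time (Khachiyan, 1979).

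### 1.3 A short survey

Rankin (1938) observed that $\Psi\le x^\alpha\zeta(\alpha,y)$ for every $\alpha>0$. Hildebrand and Tenenbaum (1986) refined this into a saddle point formula with relative error $O(\ln y/\ln x+\ln y/y)$, which Hunter and Sorenson (1997) made into an algorithm. That error is fixed by $x$ and $y$ and cannot be reduced by computing longer. Our Proposition 2.3 is a crude relative of the saddle point formula, for which we give a short direct proof.

Our generator is a Boltzmann sampler in the sense of Duchon, Flajolet, Louchard and Schaeffer (2004). It treats repeated factors as in the multiset construction of Flajolet, Fusy and Pivoteau (2007). The device of drawing integers and discarding the composite ones is from Kalai (2003).

Our counting algorithm rounds the primes to a geometric grid, as Bernstein (2002) does. Like Parsell and Sorenson (2006), it uses only the number of primes in each cell. The rounded problem is solved by compressing step functions, as in the deterministic schemes for counting knapsack solutions (Gopalan et al., 2011; Halman, 2016).

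## 2. An Ambiguous Description of Smooth Numbers

Here we prove the inequality on which both algorithms depend, and derive from it a converse to Rankin's bound.

### 2.1 The description

We borrow the following terminology from Santini (1999).

**Definition 2.1.** A *description* of a finite set $A$ is a finite set $T$ with a surjection $f:T\to A$. The *ambiguity* of $a\in A$ is $\#f^{-1}(a)$.

If no ambiguity exceeds $D$, then $\#T\le D\cdot\#A$.

**Lemma 2.2.** $\displaystyle\sum_{d\in S}\min\{x/d,\;y\}\le 4n^2\,\Psi.$

*Proof.* Put $b(d)=\min\{x/d,y\}$ and $T=\{(d,p):d\in S,\ p\le b(d)\}$. The map $(d,p)\mapsto dp$ makes $T$ a description of $S\setminus\{1\}$. The ambiguity of $m$ is its number of distinct prime factors, so $\#T\le n\Psi$.

If $b(d)\ge2$, then (1) gives $b(d)\le 3n\,\pi(b(d))$. Since $\#T=\sum_{d\in S}\pi(b(d))$, we obtain

$$\sum_{d\in S}b(d)\le 3n\,\#T+2\Psi\le(3n^2+2)\Psi\le4n^2\Psi. \qquad\blacksquare$$

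### 2.2 A converse to Rankin's bound

**Proposition 2.3.** For all $x\ge y\ge 2$ there is an $\alpha\in(0,1)$ such that

$$\sum_{p\le y}p^{-\alpha}=O(n)\qquad\text{and}\qquad x^\alpha\zeta(\alpha,y)=O(n^6)\,\Psi .$$

*Proof.* For $\alpha>0$ put $q_p=p^{-\alpha}$. Let $v_p$, for $p\le y$, be independent random variables with $\Pr\{v_p=j\}=(1-q_p)q_p^{\,j}$ for $j\ge0$. The integer $Z=\prod_{p\le y}p^{v_p}$ takes each smooth value $d$ with probability $d^{-\alpha}/\zeta(\alpha,y)$. Let $P(\alpha)=\Pr\{Z\le x\}$, which is a polynomial in the $q_p$.

We differentiate $P$ one variable at a time, as in the Margulis–Russo formula. Fix $p$ and all exponents other than $v_p$. The event $Z\le x$ is then either impossible or of the form $v_p\le j$. In the second case its probability is $1-q_p^{\,j+1}$, whose derivative with respect to $\alpha$ is

$$(j+1)\,q_p^{\,j+1}\ln p=\frac{q_p\ln p}{1-q_p}\,(j+1)\Pr\{v_p=j\}.$$

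Moreover, $v_p=j$ holds exactly when $Z\le x<pZ$. Hence

$$P'(\alpha)=\sum_{p\le y}\frac{q_p\ln p}{1-q_p}\;\mathrm E\big[(v_p+1)\,\mathbf 1\{Z\le x<pZ\}\big]\ \ge 0. \tag{2}$$

Next we choose $\alpha$. All integers up to $y$ belong to $S$, so (1) gives $P(1)\ge \ln y/\zeta(1,y)\ge 2c$ for an absolute constant $c>0$. On the other hand, $P(\alpha)\le x/\zeta(\alpha,y)$ tends to $0$ as $\alpha\to0$. Thus $P(\alpha_0)=P(1)/2$ for some $\alpha_0\in(0,1)$. By the mean value theorem and the monotonicity of $P$, some $\alpha\in(\alpha_0,1)$ satisfies

$$P(\alpha)\ge c\qquad\text{and}\qquad P'(\alpha)\ge c .$$

The first of these inequalities has two consequences.

(i) Since $Z\le x$ forces $v_2<n$, we have $c\le1-q_2^{\,n}\le n(1-q_2)$. Therefore $1/(1-q_p)\le n/c$ for every $p$.

(ii) Let $\omega$ be the number of distinct prime factors of $Z$. Since $Z\le x$ forces $\omega<n$,

$$c\le 2^n\,\mathrm E[2^{-\omega}]=2^n\prod_{p\le y}\Big(1-\frac{q_p}2\Big)\le 2^n\exp\Big(-\frac12\sum_{p\le y}q_p\Big).$$

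Therefore $\sum_{p\le y}q_p=O(n)$, which is the first claim.

In (2) we have $\ln p\le n$. On the event $Z\le x<pZ$ we also have $v_p+1\le n$ and $x/y<Z\le x$. Together with (i) and (ii), this gives

$$c\le P'(\alpha)\le O(n^4)\,\Pr\{x/y<Z\le x\}.$$

Finally, by $\alpha<1$ and Lemma 2.2,

$$x^\alpha\zeta(\alpha,y)\,\Pr\{x/y<Z\le x\}=\sum_{\substack{d\in S\\ d>x/y}}\Big(\frac xd\Big)^{\alpha}\le\sum_{\substack{d\in S\\ d>x/y}}\frac xd\le4n^2\Psi .$$

The last two displays give the second claim. $\blacksquare$

## 3. Uniform Random Generation

The generator cannot list the primes up to $y$, and it does not know exactly how many of them lie in a given interval. We arrange its random choices so that all this unknown information enters through a single factor, common to every output.

**Theorem 3.1.** The smooth numbers admit a u.r.g. that works in time polynomial in $\log x$ and returns each number together with its prime factorization.

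The theorem follows from two lemmas about a single trial. The first shows that a trial is exactly uniform. The second shows that it succeeds often enough for a suitable value of its parameter.

### 3.1 A single trial

For an integer $a$ with $2\le a\le x$, let $h(a)=\lceil n\log_2a\rceil$. This is the least $h$ with $2^h\ge a^n$, and it is at most $n^2$. Put

$$H=h(x)+n,\qquad M=\kappa n^6,$$

where the positive integer constant $\kappa$ is fixed in Lemma 3.3. Note that $H\le n(\log_2x+2)$ and $H\le n^2+n\le n^3$.

A trial depends on a parameter $\theta$ from the set $\Theta=\{i/(2H):0<i<2H\}$. Let

$$B(\theta)=\sum_{a=2}^{y}\sum_{r=1}^{n}\frac{\theta^{\,r\,h(a)}}{r}.$$

When $B(\theta)\le M$, a *draw* returns each pair $(a,r)$ occurring in this sum with probability $\theta^{\,r\,h(a)}/(rM)$, and returns a blank otherwise. The draw is *good* if it returns a pair with $a$ prime, and *bad* in all other cases. Let $W$ be the probability of a good draw. The algorithm never computes $W$.

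**Algorithm 1.** One trial of the generator.

```
procedure Trial(θ)
  if B(θ) > M then return ⊥
  m ← 1, s ← 0, k ← 0, b ← 0
  while b < M and k < n do
      make an independent draw
      if it is a good draw (a, r) then
          m ← m·a^r,  s ← s + r·h(a),  k ← k + 1
      else
          b ← b + 1
  if m > x then return ⊥
  with probability θ^(H−s) · M^k / (M(M+1)···(M+k−1)) return m
  return ⊥
```

Suppose $m\le x$ when the loop ends. Then $k<n$, and the exponents $r$ of the good draws sum to less than $n$. Hence $s\le n\log_2 m+n\le H$, so the acceptance probability is at most $1$. The good draws also give the factorization of $m$.

**Lemma 3.2.** If $B(\theta)\le M$, then Trial$(\theta)$ returns each $m\in S$ with probability $(1-W)^M\,\theta^H$.

*Proof.* Fix $m\in S$ and a sequence $(p_1,r_1),\dots,(p_k,r_k)$ with $\prod_i p_i^{r_i}=m$. Necessarily $k<n$ and every $r_i<n$, so the cutoffs in the algorithm exclude no such sequence. Put $s=\sum_i r_i\,h(p_i)$.

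The probability that exactly this sequence of good draws precedes the $M$-th bad draw is

$$\binom{M+k-1}{k}(1-W)^M\,\frac{\theta^{s}}{M^k\,r_1\cdots r_k}.$$

Multiplying by the acceptance probability leaves

$$(1-W)^M\,\theta^H\cdot\frac1{k!\;r_1\cdots r_k}.$$

It remains to sum $1/(k!\,r_1\cdots r_k)$ over all sequences with product $m$. If $m=\prod_p p^{e_p}$, this sum is the coefficient of $\prod_p z_p^{e_p}$ in the formal series

$$\exp\Big(\sum_{p\le y}\sum_{r\ge1}\frac{z_p^{\,r}}r\Big)=\prod_{p\le y}\frac1{1-z_p},$$

and so it equals $1$. $\blacksquare$

**Lemma 3.3.** If $\kappa$ is a large enough absolute constant, then for some $\theta\in\Theta$ the procedure Trial$(\theta)$ returns an element of $S$ with probability $\Omega(n^{-6})$.

*Proof.* Take $\alpha$ from Proposition 2.3 and put $\theta=\lfloor 2H\cdot2^{-\alpha/n}\rfloor/(2H)$. Since $1/2<2^{-\alpha/n}<1$, we have $\theta\in\Theta$ and

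$$2^{-\alpha/n}(1-1/H)\le\theta\le2^{-\alpha/n}.$$

It follows that

$$\theta^{h(a)}\le a^{-\alpha}\qquad\text{and}\qquad \theta^H\ge\tfrac14(4x)^{-\alpha}\ge\tfrac1{16}\,x^{-\alpha}. \tag{3}$$

By (1), every interval $[2,t]$ with $t\le y$ contains at most $3n$ times as many integers as primes. Since $a^{-\alpha}$ decreases with $a$, summation by parts gives

$$B(\theta)\le n\sum_{a=2}^ya^{-\alpha}\le3n^2\sum_{p\le y}p^{-\alpha}=O(n^3).$$

Choose $\kappa$ so that $B(\theta)^2\le M$. Then $B(\theta)\le M$. Moreover $MW\le B(\theta)$, so $MW^2\le1$ and $W\le1/2$. By (3) we also have

$$MW\le\sum_{p\le y}\sum_{r\ge1}\frac{p^{-\alpha r}}r=\ln\zeta(\alpha,y).$$

Since $\ln(1-W)\ge-W-W^2$ for $0\le W\le1/2$, we get $(1-W)^M\ge1/(e\,\zeta(\alpha,y))$. By Lemma 3.2, (3) and Proposition 2.3, the probability of success is

$$\Psi\,(1-W)^M\theta^H\ \ge\ \frac{\Psi}{16e\,x^\alpha\zeta(\alpha,y)}=\Omega(n^{-6}).\qquad\blacksquare$$

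### 3.2 The generator

*Proof of Theorem 3.1.* We first implement a trial with fair coins. Every probability in Algorithm 1 is a multiple of $1/N$, where

$$N=(2H)^{n^3}\cdot n!\cdot M(M+1)\cdots(M+n-1)$$

has polynomially many bits. A trial makes at most $M+n$ random choices, so it can be driven by one uniform integer in $\{1,\dots,N^{M+n}\}$.

At the start of the trial we toss $\lceil\log_2N^{M+n}\rceil$ coins and return $\bot$ if the result falls outside this range. This multiplies the probability of every $m\in S$ by the same factor, which exceeds $1/2$.

The integers $a\le y$ with a given value of $h(a)$ form an interval, whose ends are found by binary search. The pairs $(a,r)$ therefore fall into at most $n^3$ explicit classes of equally likely pairs. Hence $B(\theta)$ can be computed, and a draw can be made, in polynomial time. Since primality is decidable in polynomial time, so is the whole trial.

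The generator runs $\kappa' n^6$ independent trials for each $\theta\in\Theta$ and returns the first result other than $\bot$, if there is one. By Lemma 3.2, every trial gives equal probability to all elements of $S$, so the generator does too. By Lemma 3.3, a large enough constant $\kappa'$ makes the probability that all trials fail less than $1/4$. $\blacksquare$

## 4. Approximate Counting

To count, we replace the primes by a rounded system with polynomially many distinct values. Lemma 2.2 bounds the effect of this replacement, and dynamic programming counts the products in the rounded system.

**Theorem 4.1.** The function $\Psi(x,y)$ admits a fully polynomial deterministic approximation scheme.

We need additive estimates of $\pi$. These are supplied by the following statement, proved in the appendix.

**Proposition 4.2.** Given an integer $X\ge1$ and a rational $\eta\in(0,1)$, one can compute $\pi(X)$ within additive error $\eta X$, deterministically, in time polynomial in the input length and $1/\eta$.

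### 4.1 Rounding the primes

For an integer $K\ge2$, the *grid of order $K$* is the sequence

$$t_0=1,\qquad t_{j+1}=t_j+\lceil t_j/K\rceil .$$

Its $j$-th *cell* is the set of integers in $[t_j,t_{j+1})$. The following properties are immediate.

- A cell is a singleton exactly when $t_j\le K$. In particular, $t_1=2$.
- Every element of the $j$-th cell is smaller than $(1+1/K)\,t_j$.
- We have $(1+1/K)\,t_j\le t_{j+1}\le2t_j$, so only $O(K\log X)$ cells meet $[1,X]$ when $X\ge 2$.

Take $K=\lceil96n^3/\varepsilon\rceil$, and let $J$ be the last index with $t_J\le y$. For $1\le j\le J$, let $N_j$ be the number of primes $p\le y$ in the $j$-th cell.

The number $N_j$ is a difference of two values of $\pi$ at arguments below $2t_j$. Proposition 4.2 with $\eta=K^{-2}$ thus gives an estimate $\tilde N_j$ with $|\tilde N_j-N_j|\le4t_j/K^2$. Put

$$N_j'=\max\{0,\ \lceil\tilde N_j-4t_j/K^2\rceil\}.$$

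Then

$$0\le N_j-N_j'\le\frac{8t_j}{K^2}\le\frac{8\,(t_{j+1}-t_j)}K .$$

For the analysis only, call the $N_j'$ smallest primes of the $j$-th cell *retained*, and call all other primes up to $y$ *omitted*. Summing the last inequality over the cells with $t_j\le t$ gives

$$\#\{\text{omitted primes}\le t\}\le16\,t/K\qquad\text{for every } t\ge1. \tag{4}$$

If $m$ is a product of retained primes, let $\rho(m)$ be the result of replacing each prime factor by the first element of its cell. Let $R$ be the number of such integers $m$ with $\rho(m)\le x$.

An integer counted by $R$ has fewer than $n$ prime factors, since each is rounded to at least $2$. Therefore it satisfies

$$m\le(1+1/K)^n\,x\le(1+2n/K)\,x\le2x. \tag{5}$$

**Lemma 4.3.** $|R-\Psi|\le\varepsilon\Psi/3$.

*Proof.* Since $\rho(m)\le m$, an element of $S$ is missed by $R$ only if it has an omitted prime factor $p$. It then equals $dp$ with $d\in S$ and $p\le\min\{x/d,y\}$. By (4) and Lemma 2.2, the number of such elements is at most

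$$\frac{16}K\sum_{d\in S}\min\{x/d,y\}\le\frac{64n^2}K\,\Psi\le\frac\varepsilon3\,\Psi .$$

Conversely, let $m$ be counted by $R$ but not belong to $S$. Then $m$ is smooth and $\rho(m)\le x<m$. Some prime factor $p$ of $m$ is therefore changed by the rounding, which forces $p>K$.

Write $m=dp$. By (5) we have $d\in S$ and

$$\frac xd<p\le\Big(1+\frac{2n}K\Big)\frac xd .$$

Since $K<p\le y$, these inequalities give $K/2<x/d<y$. For a fixed $d$, the number of possible $p$ is thus at most

$$\frac{2n}K\cdot\frac xd+1\le\frac{2n+2}K\cdot\frac xd\le\frac{3n}K\min\{x/d,y\}.$$

By Lemma 2.2, there are at most $12n^3\Psi/K\le\varepsilon\Psi/3$ such integers $m$. The two errors have opposite signs, and the lemma follows. $\blacksquare$

### 4.2 Counting the rounded products

**Lemma 4.4.** From the numbers $t_j$ and $N_j'$ one can compute a number in $[(1-\varepsilon/3)R,\ R]$ in time polynomial in $n$ and $1/\varepsilon$.

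*Proof.* For an integer $0\le z\le x$, let $R_j(z)$ be the number of products $m$ of retained primes from the cells $1,\dots,j$ with $\rho(m)\le z$. Then $R_0(z)=\min\{z,1\}$ and $R=R_J(x)$. By (5), every $R_j(z)$ is at most $2x$.

Let $c_{j,k}$ be the number of multisets of size $k$ from a set of $N_j'$ elements. For $k<n$, this is a binomial coefficient with $O(n^2)$ bits. Splitting according to the number of factors taken from the $j$-th cell gives

$$R_j(z)=\sum_{k=0}^{n-1}c_{j,k}\,R_{j-1}\big(\lfloor z/t_j^{\,k}\rfloor\big). \tag{6}$$

Put $\sigma=1/\lceil3J/\varepsilon\rceil$ and $\tilde R_0=R_0$. To define $\tilde R_j(z)$, evaluate the right side of (6) with $\tilde R_{j-1}$ in place of $R_{j-1}$. The result is $0$ for $z=0$, and we keep this value. For $z\ge1$ the result is at least $1$, and we round it down to a power of $1+\sigma$. By induction, $\tilde R_j$ is nondecreasing and

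$$(1+\sigma)^{-j}R_j\le\tilde R_j\le R_j .$$

Since $(1+\sigma)^{-J}\ge1-\varepsilon/3$, the number $\tilde R_J(x)$ has the required accuracy.

As for the time, $\tilde R_j$ takes only $O(n/\sigma)$ values, each a rational number of polynomial length. We store it as the list of the least arguments at which these values are reached. Given the list for $\tilde R_{j-1}$, any single value $\tilde R_j(z)$ is computable in polynomial time. Binary search on $z$ then yields the list for $\tilde R_j$. There are $J=O(Kn)$ stages, so the total time is polynomial. $\blacksquare$

*Proof of Theorem 4.1.* Compute the $N_j'$ with $2J$ calls to Proposition 4.2, and apply Lemma 4.4. By Lemma 4.3, the result lies between $(1-\varepsilon/3)^2\Psi\ge(1-\varepsilon)\Psi$ and $(1+\varepsilon/3)\Psi$. $\blacksquare$

## 5. A Simple Application

Applications often call for smooth numbers of a prescribed binary length. One more description reduces this case to the previous ones.

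**Corollary 5.1.** The set $S'$ of smooth integers in $(x/2,x]$ admits a polynomial time u.r.g., and $\#S'$ admits a fully polynomial deterministic approximation scheme.

*Proof.* Send each $m\in S$ to the unique number $2^jm$, with $j\ge0$, that lies in $(x/2,x]$. This makes $S$ a description of $S'$ with ambiguity at most $n$, so $\#S'\ge\Psi/n$.

To generate, run the u.r.g. of Theorem 3.1 $O(n)$ times and return the first output that lies in $S'$.

To count, use $\#S'=\Psi(x,y)-\Psi(\lfloor x/2\rfloor,y)$ and approximate both terms within relative error $\varepsilon/(2n)$. The second term is simply $\lfloor x/2\rfloor$ when $y>\lfloor x/2\rfloor$. The total error is at most $\varepsilon\Psi/n\le\varepsilon\,\#S'$. $\blacksquare$

## 6. Conclusions and Open Problems

Smooth numbers can be generated exactly uniformly, and counted approximately without randomness, in polynomial time over the whole range $x\ge y\ge2$.

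We have made no attempt to optimize the exponents, and they are too large for practical use. It would be useful to know whether exact uniformity can be had at a cost close to that of the heuristic generator of Bach and Sorenson.

Our methods also do not reach very short intervals, such as $[x,x+\sqrt x\,]$, or residue classes to exponentially large moduli. In both cases the rounding of Section 4 destroys the relevant information, and rejection from $S$ is too slow.

## Appendix. Technicalities

We prove Proposition 4.2. An estimate of this kind should also follow from the analytic method of Lagarias and Odlyzko (1987), and we claim no novelty for the statement. The elementary argument below solves Chebyshev's identity approximately and controls the error by Möbius inversion. It is in the spirit of Diamond and Erdős (1980).

Let $\Lambda$ be the von Mangoldt function, let $\mu$ be the Möbius function, and put $\psi(t)=\sum_{m\le t}\Lambda(m)$. For a function $F$ that vanishes on $(0,1)$, write $F^*(t)=\sum_{k\ge1}F(t/k)$. We use the classical identities

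$$\psi^*(t)=\ln\big(\lfloor t\rfloor!\big),\qquad F(t)=\sum_{k\le t}\mu(k)\,F^*(t/k). \tag{7}$$

*Proof of Proposition 4.2.* Put $\ell=2+\lceil\log_2X\rceil$. Both $\ln(4X)$ and $\sum_{k\le2X}1/k$ are at most $\ell$.

If $X\le(4\ell/\eta)^2$, compute $\pi(X)$ by sieving. Otherwise take the grid of order $K=\lceil64\ell^3/\eta\rceil$, and let $t_J\le2X$ be its first point beyond $X$.

*The linear system.* For $1\le i\le J$, compute a rational $L_i$ with $|L_i-\ln(t_i!)|\le t_i/K$. This is done by direct summation when $t_i\le K$, and by Stirling's formula otherwise.

For unknowns $a_1,\dots,a_J\ge0$, let $F(t)=\sum_{t_j\le t}a_j$. Then $F^*(t)=\sum_ja_j\lfloor t/t_j\rfloor$. Consider the linear inequalities

$$|F^*(t_i)-L_i|\le\frac{2\ell^2t_i}K\qquad(1\le i\le J). \tag{8}$$

*The system is feasible.* Let $a_j$ be the sum of $\Lambda$ over the $j$-th cell. For $1\le t\le t_J$, fewer than $t/K$ elements of the cell containing $\lfloor t\rfloor$ exceed $t$. Hence $0\le F(t)-\psi(t)\le\ell t/K$. Summing over the arguments $t/k$ gives $0\le F^*(t)-\psi^*(t)\le\ell^2t/K$, so (8) holds. We can therefore find a rational solution of (8) in polynomial time.

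*Every solution is close to $\psi$.* Let $F$ come from any solution. At the grid points, (7) and (8) give

$$|F^*(t_i)-\psi^*(t_i)|\le3\ell^2t_i/K,$$

and this also holds trivially at $t_0=1$. Both $F^*$ and $\psi^*$ are nondecreasing and depend only on $\lfloor t\rfloor$.

Suppose that $t\le X$ and $t_i<\lfloor t\rfloor<t_{i+1}$. Then the $i$-th cell is not a singleton, so $t_i>K$ and $t_{i+1}-t_i\le2t/K$. Thus $\psi^*$ increases by at most $2\ell t/K$ between $t_i$ and $t_{i+1}$. Since $t_{i+1}\le2t$, monotonicity gives

$$|F^*(t)-\psi^*(t)|\le\frac{8\ell^2t}K\qquad(1\le t\le X).$$

The inversion formula in (7) now yields

$$|F(t)-\psi(t)|\le\frac{8\ell^3t}K\le\frac{\eta t}8\qquad(1\le t\le X). \tag{9}$$

*From $\psi$ to $\pi$.* By partial summation and (9),

$$\Big|\sum_{t_j\le X}\frac{a_j}{\ln t_j}-\sum_{2\le m\le X}\frac{\Lambda(m)}{\ln m}\Big|
=\Big|\frac{F(X)-\psi(X)}{\ln X}+\int_2^X\frac{F(t)-\psi(t)}{t\ln^2t}\,dt\Big|\le\frac{\eta X}2,$$

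where the first sum runs over $j\ge1$. The second sum exceeds $\pi(X)$ only by the contribution of the proper prime powers. That contribution is at most $\ell\sqrt X\le\eta X/4$. We output the first sum, evaluated within $\eta X/4$. $\blacksquare$
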